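\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\def\Q{{\bf Q}}\def\C{{\bf C}}\def\G{{\bf G}}\def\one{{\bf 1}}
\def\sd{\mathscr D}\def\scc{\mathscr C}\def\sv{\mathscr V}\def\sy{\mathscr Y}
\def\wh{\widehat}\def\fU{\mathfrak U}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\RigDA}{RigDA}\DeclareMathOperator{\DA}{DA}
\DeclareMathOperator{\Chow}{Chow}\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\cind}{c-Ind}\DeclareMathOperator*{\colim}{colim}

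\begin{document}
\title{Hyodo--Kato cohomology of local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the compactly supported Hyodo--Kato cohomology of any local Shimura variety is a finitely generated smooth representation, and that its isotypic Euler characteristics, with their Hecke and Weil group actions, equal the $\ell$-adic ones. The part attached to a supercuspidal parameter lies in the middle degree and has the same semisimplification as its $\ell$-adic counterpart. In particular, the known cases of the Kottwitz conjecture hold for $\ell=p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The purpose of this paper is to relate the compactly supported Hyodo--Kato cohomology of local Shimura varieties to the local Langlands correspondence.

Achinger, Gilles and Nizio{\l} \cite{AGN} express the compactly supported $p$-adic pro-\'etale cohomology of a smooth partially proper variety, in a stable range, through its Hyodo--Kato and ${\bf B}^+_{\rm dR}$-cohomologies. They carry out the computation for Drinfeld's space. For a general local Shimura variety one expects the Hyodo--Kato term to look like $\ell$-adic cohomology, which is the subject of the Kottwitz conjecture. We prove such a comparison for all reductive groups.

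\subsection{Definitions}
Let $C$ be the completion of $\overline{\Q}_p$ and $k$ its residue field. Let $(\G,b,\mu)$ be a local Shimura datum over $\Q_p$ with reflex field $E$ \cite[Lecture 24]{SW}. Put $G=\G(\Q_p)$ and $J=\G_b(\Q_p)$. For $K\subset G$ compact open, let $X_K$ be the local Shimura variety of level $K$ over $C$. It is smooth and partially proper, of pure dimension $d$. The group $G\times J$ acts on the tower $(X_K)_K$, and the Weil descent datum gives a commuting semilinear action of $W_E$.

Fix a prime $\ell\neq p$, an isomorphism $\overline{\Q}_\ell\simeq\C$ with the field of complex numbers, and an embedding $\breve{\Q}_p\to\C$. Set
\[
H^i_{\ell,c}(X_K):=H^i_c(X_K,\Q_\ell)\otimes_{\Q_\ell}\C,\qquad
H^i_{p,c}(X_K):=H^i_{{\rm HK},c}(X_K)\otimes_{\breve{\Q}_p}\C .
\]
The first group is Huber's and the second is that of \cite{AGN}. We make $W_E$ act linearly on Hyodo--Kato cohomology by Fontaine's rule: if $w$ induces $x\mapsto x^{p^n}$ on $k$, it acts by $w\circ\varphi^{-n}$.

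Let $\omega\in\{\ell,p\}$ and let $\rho$ be an admissible complex representation of $J$. Write $\Tor^J_j(V,\rho)$ for the smooth homology of $J$ with values in $V\otimes\rho$, and put
\begin{align*}
\chi_\omega(K,\rho)&:=\sum_{i,j}(-1)^{i+j}\big[\Tor_j^J(H^i_{\omega,c}(X_K),\rho)\big],\\
H^i_\omega[\rho]&:=\colim_K\Tor_0^J(H^i_{\omega,c}(X_K),\rho).
\end{align*}
The first expression is meant in the Grothendieck group of finite dimensional $\mathscr H_K\otimes\C[W_E]$-modules, where $\mathscr H_K$ is the Hecke algebra of $(G,K)$. Part of the theorem below is that it makes sense for $\omega=p$.

A semisimple $L$-parameter $\phi$ is called \emph{supercuspidal} if it factors through no proper Levi subgroup of ${}^L\G$. Its centralizer $S_\phi\subset\wh G$ is then finite modulo the center of $\wh G$. The \emph{parameter} of an irreducible representation always means the one constructed by Fargues and Scholze \cite{FS}.

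\subsection{Main results}
\begin{theorem}\label{main}
Let $(\G,b,\mu)$ be any local Shimura datum.
\begin{enumerate}
\item {\rm (Finiteness)} Each $H^i_{{\rm HK},c}(X_K)$ is a smooth, finitely generated representation of $J$.
\item {\rm (Comparison)} For every admissible $\rho$ and every $K$,
\[\chi_p(K,\rho)=\chi_\ell(K,\rho).\]
\item {\rm (Supercuspidal part)} Let $b$ be basic and let $\rho$ be irreducible with supercuspidal parameter.
\begin{enumerate}
\item For $\omega\in\{\ell,p\}$, the component of $H^i_{\omega,c}(X_K)$ in the Bernstein block of $\rho^\vee$ is zero for $i\neq d$ and projective for $i=d$.
\item The $G\times W_E$-representations $H^d_p[\rho]$ and $H^d_\ell[\rho]$ have finite length and isomorphic semisimplifications.
\item The Hyodo--Kato monodromy operator vanishes on $H^d_p[\rho]$.
\end{enumerate}
\end{enumerate}
\end{theorem}

By the Hyodo--Kato isomorphism of \cite{AGN}, the assertions about $G\times J$ hold for compactly supported de Rham cohomology as well.

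The dual of $\Tor_j^J(V,\rho^\vee)$ is $\Ext^j_J(V,\rho)$. So Theorem \ref{main} carries every known case of the Kottwitz conjecture over to Hyodo--Kato cohomology. For instance, combined with \cite[Th.~1.0.2]{HKW} it gives the following, in the notation and conventions of that paper.

\begin{corollary}
Let $b$ be basic, and assume the refined local Langlands correspondence for $\G$ and $\G_b$. Let $\phi$ be a discrete parameter whose packet $\Pi_\phi(\G)$ consists of supercuspidal representations. Let $\rho\in\Pi_\phi(\G_b)$ have supercuspidal Fargues--Scholze parameter. Then $\colim_K\Hom_J(H^i_{p,c}(X_K),\rho)$ vanishes for $i\ne d$. For $i=d$ its class in the Grothendieck group of $G$ is
\[
\sum_{\pi\in\Pi_\phi(\G)}\dim\Hom_{S_\phi}(\delta_{\pi,\rho},r_\mu)\,[\pi].
\]
\end{corollary}

Where the $\ell$-adic Weil group action is known, as in \cite{HT} and \cite{Shin}, the same formulas describe the semisimplified Weil group action on Hyodo--Kato cohomology.

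The proof compares both cohomologies with one motive. Parts (1) and (2) come from Scholze's motivic sheaves on $\Bun_\G$ \cite{S2}, together with a trace computation on weight complexes.

Part (3) needs another idea, since a motive with zero $\ell$-adic realization is not known to have zero $p$-adic realization. We use a third realization, defined by numerical equivalence. Its homology bounds that of the other two from above, and its Betti numbers are invariant under complex conjugation of the coefficients. Conjugation and adjunction show that a Hecke operator spreads $\rho$ over a range of degrees symmetric about zero. Iterating the operator would widen this range indefinitely, which the finiteness of $S_\phi$ modulo the center forbids.

\begin{remark}
\begin{enumerate}
\item The closest earlier results are the following. Colmez, Dospinescu and Nizio{\l} \cite{CDN} treat the Drinfeld tower in dimension one. Junger \cite{Ju} treats the de Rham cohomology of the first Drinfeld covering. Su \cite{Su} and Dospinescu--Nizio{\l} \cite{DN} compare dual towers, and \cite{DN} proves admissibility for the Drinfeld tower.
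\item The $\ell$-adic case of (1) is \cite[Th.~IX.3.1]{FS}, and we follow its proof. Hansen \cite{Ha} proved $\ell$-adic concentration in the middle degree under a global uniformization hypothesis. The use of motives here follows Scholze, who notes in \cite[Rem.~2.1]{S2} that his independence of $\ell$ for $L$-parameters extends to $\ell=p$. Lemma \ref{bounded} is a variant of the analysis of elliptic parameters in \cite[\S X.2]{FS}.
\item For parameters that are not supercuspidal we compare only Euler characteristics. We do not prove that the individual groups, or the monodromy operators, agree.
\end{enumerate}
\end{remark}

\subsubsection*{Notation and conventions}
We work with stable $\infty$-categories. Monoidal functors between categories of motives or complexes are symmetric monoidal. Degrees are cohomological and $H_n=H^{-n}$.

For a $p$-adic reductive group $H$, we write $D(H)$ for the derived category of smooth complex representations and $(-)_H$ for derived coinvariants. We use Bernstein's theory freely. In particular, the compact objects of $D(H)$ are the bounded complexes with finitely generated cohomology, and a finitely generated admissible representation has finite length.

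\section{Motives over $C$ and their realizations}
In this section we identify two categories of motives over $C$ and compare three realization functors.

\subsection{Rigid analytic motives}
Let $\DA(k)$ and $\RigDA(C)$ be the categories of algebraic and rigid analytic \'etale motives with rational coefficients. Write $M(X)$ for the homological motive of a smooth variety $X$. There is a monoidal functor $\xi\colon\DA(k)\to\RigDA(C)$ with $\xi M(\fU_k)=M(\fU_C)$ for smooth formal schemes $\fU$ over $\mathscr O_C$. Put $\sd:=\RigDA(C)\otimes_\Q\C$, and let $\Chow$ be the category of Chow motives over $k$ with complex coefficients. We use the following results.

\smallskip
(R1) \cite[\S3]{AGV}, \cite[\S4]{BGV}. The objects $\xi N$, with $N$ compact, are dualizable compact generators of $\RigDA(C)$. The right adjoint of $\xi$ sends $\one$ to $\one\oplus\one(-1)[-1]$.

\smallskip
(R2) \cite[\S4]{BGV}. The compact objects of $\sd$ have a bounded weight structure, and $\xi$ identifies $\Chow$ with the homotopy category of its heart. So a compact $P$ has a weight complex $P_\bullet\in K^b(\Chow)$ and functorial weight spectral sequences \cite{Bo}. The functor $P\mapsto P_\bullet$ is monoidal \cite{Ao}.

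\smallskip
(R3) \cite[\S2.10]{AGV}, \cite[\S3]{BKV}, \cite[\S4]{BGV}. For $\omega\in\{\ell,p\}$ there is a colimit-preserving monoidal functor $R_\omega\colon\sd\to D(\C)$ with $H_iR_\omega M(U)=H^i_\omega(U)^\vee$ for $U$ smooth and quasi-compact. Here $H^i_\omega$ is $\ell$-adic, resp.\ overconvergent Hyodo--Kato, cohomology with scalars extended to $\C$. On Chow motives $R_\omega\xi$ computes $\ell$-adic, resp.\ crystalline, homology.

\smallskip
If $X$ is smooth and partially proper of pure dimension $d$, then
\begin{equation}\label{homology}
H_iR_\omega M(X)=\colim_{U\subset X}H^i_\omega(U)^\vee\simeq H^{2d-i}_{\omega,c}(X)(d),
\end{equation}
where $U$ runs over the quasi-compact opens. For $\omega=\ell$ this follows from Poincar\'e duality and \cite[Prop.~2.1]{Hu}. For $\omega=p$ it follows from duality for quasi-compact dagger varieties, codescent, and the comparison of dagger and rigid theories \cite[\S\S4.3, 4.4, 5.4]{AGN}. The twist $(d)$ is the same character of the Weil group in both cases.

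\subsection{Comparison with Berkovich motives}
Let $\sd_{\rm mot}(\Spd C)$ be Scholze's category of Berkovich motives, with rational coefficients. It is unchanged by tilting. We use the following facts from \cite{S1}.

\smallskip
(S1) A presheaf $X$ on perfectoid $C$-algebras has a free motive $\Q[X]$. This functor is monoidal, preserves colimits, inverts arc-local equivalences and contracts the closed unit ball. The reduced motive of ${\bf P}^1$ is invertible, and $\Hom(\one,\one(1)[1])=(C^\times/(1+\mathfrak m_C))\otimes\Q$. For $f\colon X\to\Spd C$ smooth and partially proper, $\Q[X]=f_\sharp\one$, where $f_\sharp$ is left adjoint to $f^*$.

\smallskip
(S2) Pullback from $k$ is a monoidal functor $\eta\colon\DA(k)\to\sd_{\rm mot}(\Spd C)$ with $\eta M(Y)=\Q[Y^{\rm an}_{C^\flat}]$. The objects $\eta N$, with $N$ compact, are compact generators. The right adjoint of $\eta$ sends $\one$ to $\one\oplus\one(-1)[-1]$.

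\smallskip
By (S1) and the universal property of $\RigDA(C)$, the assignment $X\mapsto\Q[X]$ extends to a colimit-preserving monoidal functor
\[r\colon\RigDA(C)\to\sd_{\rm mot}(\Spd C).\]
It commutes with pullback along continuous automorphisms of $C$. The next statement is presumably known to experts.

\begin{proposition}\label{berk}
The functor $r$ is an equivalence.
\end{proposition}
\begin{proof}
We first show that $r\xi\simeq\eta$. For $Y$ smooth over $k$, let $Y^\natural$ be the presheaf $A\mapsto Y(A^\circ/A^{\circ\circ})$. It is unchanged by tilting. If $\fU$ is a smooth formal scheme with special fiber $Y$, reduction gives a map $\fU_C\to Y^\natural$, natural in $\fU$ and compatible with products. We claim that $\Q[\fU_C]\simeq\Q[Y^\natural]$.

The claim is Zariski local on $\fU$, so let $\fU$ be affine and \'etale over formal affine $n$-space. The pair $(A^\circ,A^{\circ\circ})$ is henselian. Hence the reduction map is surjective, and the $m$-th term of its \v Cech nerve is the product of $\fU_C$ with an open ball of dimension $mn$. An open ball is an increasing union of closed balls, so its motive is $\one$. This proves the claim.

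The same argument over $C^\flat$ identifies $\Q[Y^\natural]$ with the motive of the generic fiber of the constant formal scheme defined by $Y$. That generic fiber lies in $Y^{\rm an}_{C^\flat}$, with equality if $Y$ is projective. Twists of motives of smooth projective varieties generate $\DA(k)$, so $r\xi\simeq\eta$.

We obtain a map between the values at $\one$ of the right adjoints of $\xi$ and $\eta$. This is an endomorphism of $\one\oplus\one(-1)[-1]$ which preserves the unit. On the second summand it is the rational number by which $r$ acts on the line $\Hom(\one,\one(1)[1])$; here we use $k^\times\otimes\Q=0$. This number is nonzero, because the class of $p\in C^\times$ is nonzero by (S1). So the endomorphism is invertible.

By the projection formula, $r$ is fully faithful on the compact generators $\xi N$. It carries them to compact generators, hence is an equivalence.
\end{proof}

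From now on we identify the two categories.

\subsection{Traces}
Let $w\in W_{\Q_p}$ induce $\sigma^n$ on $k$, where $\sigma(x)=x^p$. Transport of structure, composed with $\varphi^{-n}$ if $\omega=p$, gives an isomorphism of $\C$-linear functors
\[\theta_w\colon R_\omega\simeq R_\omega w^*.\]
So a map $u\colon w^*P\to P$ induces an endomorphism $R_\omega(u)\theta_w$ of $R_\omega P$. For a Weil descent datum this recovers the actions defined in the introduction.

\begin{lemma}\label{trace}
Let $P\in\sd$ be compact and $u\colon w^*P\to P$. The alternating trace of $R_\omega(u)\theta_w$ on $H_*R_\omega P$ is the same for $\omega=\ell$ and $\omega=p$.
\end{lemma}
\begin{proof}
We have $w^*\xi=\xi\sigma^{n*}$. So $w^*$ preserves the weight structure, and $u$ induces maps $u_a\colon\sigma^{n*}P_a\to P_a$.

For $N\in\Chow$, let $F^n\colon N\simeq\sigma^{n*}N$ be the $n$-th iterate of relative Frobenius. On $\xi N$ the map $\theta_w$ is the one induced by $F^n$. For $\omega=\ell$ this holds because absolute Frobenius acts trivially on \'etale cohomology. For $\omega=p$ it holds because absolute Frobenius acts as $\varphi$.

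The weight spectral sequence
\begin{equation}\label{wss}
E^1_{a,i}=H_iR_\omega\xi P_a\Longrightarrow H_{a+i}R_\omega P
\end{equation}
now shows that the alternating trace is $\sum_a(-1)^a\,{\rm Tr}(u_aF^n)$. Here ${\rm Tr}$ is the categorical trace in $\Chow$, which does not involve $\omega$.
\end{proof}

\subsection{The numerical realization}
Let $\Num$ be the category of numerical motives over $k$ with complex coefficients. It is abelian and semisimple \cite{Ja}. By \cite{KM}, the K\"unneth projectors of a smooth projective variety are given by rational polynomials in Frobenius, the same for $\ell$-adic and crystalline cohomology. They grade $\Num$, which becomes Tannakian after the usual change of signs \cite{Ja}.

The category $\Num$ is an increasing union of countably many finitely generated Tannakian subcategories. Each has a fiber functor over $\C$, unique up to isomorphism \cite{De}. Hence there is an exact faithful monoidal functor $\nu=(\nu_i)$ from $\Num$ to homologically graded vector spaces with the Koszul sign rule.

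Apply $\nu$ to weight complexes, take total complexes, and extend by colimits. By (R2) this gives a colimit-preserving monoidal functor
\[R_\nu\colon\sd\to D(\C).\]
It sends $\one(1)$ to a line in degree $0$. Let $P\mapsto\overline P$ be the automorphism of $\sd$ given by complex conjugation of the coefficients.

\begin{lemma}\label{num}
Let $P\in\sd$ be compact. For all $n$:
\begin{enumerate}
\item $\dim H_nR_\omega P\le\dim H_nR_\nu P$ for $\omega\in\{\ell,p\}$;
\item $\dim H_nR_\nu\overline P=\dim H_nR_\nu P$.
\end{enumerate}
\end{lemma}
\begin{proof}
An endomorphism of a Chow motive $N$ has the same trace on $H_iR_\omega\xi N$ as on $\nu_iN$. Indeed, both are $(-1)^i$ times the categorical trace of its composite with the $i$-th K\"unneth projector. In particular these two spaces have the same dimension.

Let $f\colon N\to N'$ be a map in $\Chow$, and let $m$ be the rank of $\nu_i(f)$. By semisimplicity there is $g\colon N'\to N$ with $fgf=f$ in $\Num$. Then $\nu_i(gf)$ is an idempotent of rank $m$. So all positive powers of $gf$ have trace $m$ on $H_iR_\omega\xi N$, and $1$ is an eigenvalue of $gf$ there with multiplicity $m$. Hence $H_iR_\omega\xi(f)$ has rank at least $m$.

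Applying this to the differentials of $P_\bullet$ gives $\dim E^2_{a,i}\le\dim H_a(\nu_iP_\bullet)$ in \eqref{wss}. This proves (1).

The number $\dim H_a(\nu_iP_\bullet)$ is, up to sign, the categorical dimension of the $i$-th graded piece of the object $H_a(P_\bullet)$ of $\Num$. Conjugation preserves weight complexes, numerical equivalence and K\"unneth projectors. It also preserves categorical dimensions, since these are integers. This proves (2).
\end{proof}

\section{Motives of local Shimura varieties}
Here we attach a compact equivariant motive to $X_K$ and prove the first two parts of Theorem \ref{main}.

\subsection{Sheaves on $\Bun_\G$}
Let $\scc$ be the category of motivic sheaves on $\Bun_\G\times\Spd C$ with complex coefficients. For $c\in B(\G)$, let $i_c$ be the inclusion of the corresponding stratum, and put $G_c=\G_c(\Q_p)$. The stratum is open if $c$ is basic. We use \cite[Th.~3.1]{S2}, together with base change from $k$ to $C$ \cite[\S3]{S2}, in the following form.

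\smallskip
(B1) The category $\scc$ is compactly generated. Excision gives it a semiorthogonal decomposition into the categories $D(G_c)\otimes\sd$ of sheaves on $[\Spd C/G_c]$. The functors $i_c^*$ and $i_{c!}$ preserve compact objects. The compact objects of $D(G_c)\otimes\sd$ form the thick subcategory generated by the $\cind_U^{G_c}\C\otimes P$, with $U$ compact open and $P\in\sd$ compact.

\smallskip
Let ${\rm Hk}$ be the stack of modifications of type $\mu$ at the point of the Fargues--Fontaine curve given by $C$. Let $h_1,h_2$ be its two projections to $\Bun_\G\times\Spd C$. We order them so that the fiber of ${\rm Hk}$ over $(1,b)$ is $X_\infty=\lim_KX_K$.

Since $\mu$ is minuscule, $h_1$ and $h_2$ are fibrations in flag varieties of dimension $d$. So they are proper and smooth, and the functors $h_{i\sharp}$ exist and satisfy base change and the projection formula. Set
\[T:=h_{2\sharp}h_1^*[-d],\qquad T':=h_{1\sharp}h_2^*[-d].\]
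These are $\sd$-linear endofunctors of $\scc$. Their right adjoints preserve colimits, because the $h_i$ are proper. Hence $T$ and $T'$ preserve compact objects.

\subsection{Finiteness}
Let $f_K\colon[X_K/J]\to[\Spd C/J]$ be the structure map, and put
\[M_K:=f_{K\sharp}\one\in D(J)\otimes\sd .\]
By base change, the underlying motive of $M_K$ is $M(X_K)$, and $J$ acts on it through its action on $X_K$.

\begin{proposition}\label{compact}
The object $M_K$ is compact. For admissible $\rho$, the motive $N_K(\rho):=(M_K\otimes\rho)_J$ is compact.
\end{proposition}
\begin{proof}
We have $i_{1!}\cind_K^G\C=g_\sharp\one$ for the \'etale map $g\colon[\Spd C/K]\to\Bun_\G\times\Spd C$. Pull ${\rm Hk}$ back along $g$ on the first side and along $[\Spd C/J]\to\Bun_\G\times\Spd C$ on the second. The result is $[X_K/J]$. So base change gives
\begin{equation}\label{MK}
M_K[-d]\simeq i_b^*\,T\,i_{1!}\cind_K^G\C ,
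\end{equation}
which is compact by (B1).

The functor $(-\otimes\rho)_J$ sends $\cind_U^J\C\otimes P$ to $\rho^U\otimes P$, and $\rho^U$ is finite dimensional. So the second claim also follows from (B1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
The functor $R_\omega$ extends to $D(J)\otimes\sd\to D(J)$ and preserves compact objects. So the homology of $R_\omega M_K$ is smooth and finitely generated. By \eqref{homology} it is $H^{2d-*}_{\omega,c}(X_K)(d)$. Smoothness and finite generation descend along $\breve{\Q}_p\to\C$.
\end{proof}

\subsection{Comparison of Euler characteristics}
\begin{proof}[Proof of Theorem \ref{main}(2)]
The algebra $\mathscr H_K$ acts on $M_K$ by \eqref{MK}. On homology this is the usual Hecke action. Indeed, both actions are built from the maps in the tower, translations by $G$, and averaging over finite groups $K/K'$. The Weil descent datum gives isomorphisms $u_w\colon w^*M_K\simeq M_K$ for $w\in W_E$.

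There is a spectral sequence
\[
\Tor_j^J\big(H^{2d-i}_{\omega,c}(X_K)(d),\rho\big)\Longrightarrow H_{i+j}R_\omega N_K(\rho),
\]
equivariant for $\mathscr H_K$ and $W_E$. By (1) its terms are finite dimensional and almost all zero.

Let $h\in\mathscr H_K$ and $w\in W_E$. Apply Lemma \ref{trace} to the map $hu_w\colon w^*N_K(\rho)\to N_K(\rho)$. It shows that $h\otimes w$ has the same trace on $\chi_p(K,\rho)$ as on $\chi_\ell(K,\rho)$. These elements span $\mathscr H_K\otimes\C[W_E]$, so the two classes agree by linear independence of characters.
\end{proof}

\subsection{The basic case}
Assume from now on that $b$ is basic. Define
\[A:=i_1^*T'i_{b!},\qquad B:=i_b^*Ti_{1!}.\]
Let $\sy=[X_\infty/G\times J]$, with its projections $a_1$ to $[\Spd C/G]$, $a_2$ to $[\Spd C/J]$ and $s$ to $\Spd C$. By base change, $A=a_{1\sharp}a_2^*[-d]$ and $B=a_{2\sharp}a_1^*[-d]$. For smooth representations $\pi$ of $G$ and $\rho$ of $J$, the projection formula gives
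\begin{equation}\label{P}
P(\pi,\rho):=s_\sharp(a_1^*\pi\otimes a_2^*\rho)[-d]\simeq(\pi\otimes A(\rho))_G\simeq(B(\pi)\otimes\rho)_J .
\end{equation}
Taking $\pi=\cind_K^G\C$ and using \eqref{MK}, we get
\begin{equation}\label{AK}
A(\rho)^K\simeq N_K(\rho)[-d].
\end{equation}

\begin{lemma}\label{basic}
Let $\pi$ and $\rho$ be irreducible.
\begin{enumerate}
\item The motive $P(\pi,\rho)$ is compact. The images of $A(\rho)$ and $B(\pi)$ under $R_\ell$, $R_p$ and $R_\nu$ are bounded, with cohomology of finite length.
\item $\overline{P(\pi,\rho)}\simeq P(\overline\pi,\overline\rho)$.
\item If $\chi$ is a positive real character of $\G^{\rm ab}(\Q_p)$, then $P(\pi\otimes\chi,\rho)\simeq P(\pi,\rho\otimes\chi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Irreducible representations are compact, so $A(\rho)$ and $B(\pi)$ are compact. Then $P(\pi,\rho)$ is compact, as in Proposition \ref{compact}. By \eqref{AK} the realizations of $A(\rho)$ are also admissible, hence of finite length. The same argument, with $G$ and $J$ exchanged, applies to $B(\pi)$. This proves (1).

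Claim (2) holds because the functors in \eqref{P} are defined with rational coefficients.

For (3) we may take $\chi=|\lambda|^x$, with $x$ real and $\lambda\colon\G\to{\bf G}_m$ a rational character. On $\sy$, the modification identifies the two line bundles obtained by pushout along $\lambda$, up to a multiple of the fixed divisor given by $C$. So the two $\Q_p^\times$-torsors on $\sy$ defined by $\lambda$ are isomorphic. Hence $a_1^*\chi\simeq a_2^*\chi$.
\end{proof}

\section{Supercuspidal parameters}
We prove concentration in the middle degree for the numerical realization, and deduce Theorem \ref{main}(3).

\subsection{Hecke operators}
Let $\scc_\nu:=\scc\otimes_{\sd}D(\C)$, the base change being along $R_\nu$. The functors $i_c^*$, $i_{c!}$, $T$ and $T'$ are $\sd$-linear. So $\scc_\nu$ is glued from the categories $D(G_c)$ and inherits these functors. Until the end of \S\ref{middle}, the letters $T,T',A,B$ denote their base changes. Tate twists are trivial in $\scc_\nu$.

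Scholze \cite[\S\S4--6]{S2} constructs the Hecke operators of \cite{FS} on motivic sheaves, linearly over motives over $k$ and with their Weil--Deligne actions. We restrict these actions to the Weil group and base change to $\scc_\nu$. Together with the formal result \cite[Th.~X.1.1]{FS}, this gives the following.

\smallskip
(B2) There is a monoidal action $V\mapsto T_V$ of the representations of $\wh G$ on the compact objects of $\scc_\nu$. For a suitable irreducible $V_0$ we have $T=T_{V_0}$ and $T'=T_{V_0^\vee}$. In particular $T'$ is right adjoint to $T$.

Given $\gamma_1,\dots,\gamma_n\in W_{\Q_p}$, let $\wh G$ act on $\wh G^n$ by the corresponding twisted conjugation. Then the action extends to perfect complexes on $[\wh G^n/\wh G]$. The vector bundle attached to $V$ acts as $T_V$, and invariant functions act as excursion operators.

\smallskip
(B3) For an irreducible representation $\tau$ of $G_c$, the excursion operators act on $i_{c!}\tau$ by the same scalars as in the $\ell$-adic theory.

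This is the argument of \cite[Th.~1.2]{S2}. Since ${\rm End}(\one)=\C$, an excursion operator acts on $i_{c!}(\cind_U^{G_c}\C\otimes\one)$ by an element of the Hecke algebra, and that element does not depend on the realization.

If $c$ is basic, these scalars are given by the parameter of $\tau$. If $c$ is not basic, or if $\tau$ is not supercuspidal, they are given by a parameter factoring through a proper Levi subgroup \cite[Th.~IX.7.2, Cor.~IX.7.3]{FS}.

\smallskip
We also use that parameters are compatible with twists, contragredients and central characters \cite[Th.~I.9.6]{FS}. In the next two lemmas, $c$ is basic and $\tau$ is an irreducible representation of $G_c$ with supercuspidal parameter $\phi$.

\begin{lemma}\label{support}
For every $V$, the object $T_Vi_{c!}\tau$ vanishes on the non-basic strata. The irreducible subquotients of the cohomology of its other stalks are supercuspidal, with parameter $\phi$.
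\end{lemma}
\begin{proof}
Excursion operators commute with $T_V$. So they act on $Q=T_Vi_{c!}\tau$ by the scalars given by $\phi$. The object $i_{c'!}i_{c'}^*Q$ is obtained from $Q$ by the counit of an open immersion and the unit of a closed immersion. By adjunction, the excursion operators act on it by the same scalars.

If the stalk $i_{c'}^*Q$ is nonzero, its cohomology has an irreducible subquotient. The excursion operators act on any such subquotient through $\phi$. Now apply (B3).
\end{proof}

\begin{lemma}\label{bounded}
Put $V=V_0\otimes V_0^\vee$. There is $m_0$ such that, for every $m$, the object $T_V^m\,i_{c!}\tau$ is a direct summand of a finite sum of copies of $T_V^{m_0}i_{c!}\tau$.
\end{lemma}
\begin{proof}
The center of $\wh G$ acts trivially on $V$, so $S_\phi$ acts through a finite group. Also $V$ contains the trivial representation. Hence there is $m_0$ such that every irreducible representation of $S_\phi$ occurring in some $V^{\otimes m}$ occurs in $V^{\otimes m_0}$.

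Choose $\gamma_1,\dots,\gamma_n$ whose images generate the image of $\phi$ in ${}^L\G$, taken in its finite Galois form. They define a point of $\wh G^n$ with stabilizer $S_\phi$. Its orbit $O$ is closed, because $\phi$ is semisimple. Let $\sv$ be the equivariant vector bundle on $\wh G^n$ attached to $V$.

There is an $S_\phi$-equivariant surjection $(V^{\otimes m_0})^{\oplus e}\to V^{\otimes m}$ for some $e$. Since $\wh G$ is reductive, it extends from $O$ to an equivariant map
\[\alpha\colon(\sv^{\otimes m_0})^{\oplus e}\to\sv^{\otimes m}.\]
The support of the cokernel of $\alpha$ is closed, invariant and disjoint from $O$. So the cokernel is killed by an invariant function $f$ with $f|_O=1$.

Equivariant vector bundles on $\wh G^n$ are projective among equivariant coherent sheaves. Hence $f\cdot{\rm id}=\alpha\beta$ for some equivariant map $\beta$. Let this identity act on $i_{c!}\tau$, using (B2). By (B3), $f$ acts as $1$. This gives the required splitting.
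\end{proof}

\subsection{Concentration in the middle degree}\label{middle}
\begin{proposition}\label{degree}
If $\rho$ is an irreducible representation of $J$ with supercuspidal parameter, then $A(\rho)\in D(G)$ is concentrated in degree $0$.
\end{proposition}
\begin{proof}
Each connected component of $\Bun_\G$ has a single basic point. So Lemma \ref{support} gives $T'i_{b!}\rho=i_{1!}A(\rho)$. By Lemmas \ref{basic} and \ref{support}, the cohomology of $A(\rho)$ has finite length and is supercuspidal.

The Bernstein center separates irreducible supercuspidal representations. Hence $A(\rho)$ is a direct sum of complexes $A(\rho)_\pi$, where all constituents of the cohomology of $A(\rho)_\pi$ are isomorphic to $\pi$. We call such a complex $\pi$-primary.

Fix $\pi$ with $A(\rho)_\pi\ne0$. It has the same parameter as $\rho$. So in the same way $Ti_{1!}\pi=i_{b!}B(\pi)$, and $B(\pi)$ has a $\rho$-primary summand $B(\pi)_\rho$. Let $t$ and $t_-$ be the highest and lowest degrees in which $A(\rho)_\pi$ has cohomology. Let $t'$ be the highest such degree for $B(\pi)_\rho$.

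\smallskip
(i) \emph{Adjunction gives $t_-=-t'$.} We have
\[\RHom_J(B(\pi),\rho)\simeq\RHom_G(\pi,A(\rho)).\]
The lowest nonzero cohomology of the right side is in degree $t_-$. In particular $B(\pi)_\rho\neq0$, and the lowest nonzero cohomology of the left side is in degree $-t'$.

\smallskip
(ii) \emph{Conjugation gives $t=t'$.} By \eqref{P}, the linear dual of $R_\nu P(\pi^\vee,\rho)$ is $\RHom_G(A(\rho),\pi)$. So $t$ is the highest degree of $R_\nu P(\pi^\vee,\rho)$. Likewise $t'$ is the highest degree of $R_\nu P(\pi,\rho^\vee)$.

Choose a positive real character $\chi$ of $\G^{\rm ab}(\Q_p)$ such that $\rho_0=\rho\otimes\chi^{-1}$ has unitary central character. Then so does $\pi_0=\pi\otimes\chi^{-1}$, because $\pi$ and $\rho$ have the same parameter. Being supercuspidal, $\pi_0$ and $\rho_0$ are unitary. Thus $\pi_0^\vee\simeq\overline\pi_0$ and $\rho_0^\vee\simeq\overline\rho_0$. Lemma \ref{basic} now gives
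\[
P(\pi^\vee,\rho)\simeq P(\pi_0^\vee,\rho_0)\simeq\overline{P(\pi_0,\rho_0^\vee)}\simeq\overline{P(\pi,\rho^\vee)} .
\]
By Lemma \ref{num}(2), $t=t'$. Together with (i), this gives $t_-=-t$, and therefore $t\ge0$.

\smallskip
(iii) \emph{Iteration gives $t=0$.} Let $Q\in D(J)$ be bounded and $\rho$-primary, with cohomology of finite length and highest degree $a$. By d\'evissage, $T'i_{b!}Q=i_{1!}A(Q)$, and $A(Q)$ has a $\pi$-primary summand $A(Q)_\pi$ in degrees $\le a+t$.

Choose a map $Q\to\rho[-a]$ that is surjective on $H^a$. Its fiber is again $\rho$-primary and lies in degrees $\le a$. Hence the map
\[H^{a+t}(A(Q)_\pi)\to H^t(A(\rho)_\pi)\]
is surjective. So $A(Q)_\pi$ has highest degree exactly $a+t$. In the same way, $B(-)_\rho$ raises the highest degree of a $\pi$-primary complex by exactly $t'=t$.

Define $Q_0=\rho$ and $Q_{m+1}=B(A(Q_m)_\pi)_\rho$. Then $Q_m$ has highest degree $2mt$, and $i_{b!}Q_m$ is a direct summand of $(TT')^mi_{b!}\rho$. By Lemma \ref{bounded}, $Q_m$ is a direct summand of a finite sum of copies of the complex $i_b^*(TT')^{m_0}i_{b!}\rho$. That complex is bounded and independent of $m$. So $t=0$, and then $t_-=0$ as well.
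\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\omega\in\{\ell,p\}$. Every unramified twist $\rho'$ of $\rho$ has supercuspidal parameter. By Proposition \ref{degree} and \eqref{AK}, $R_\nu N_K(\rho')$ has homology only in degree $d$. By Lemma \ref{num}(1), the same is true of
\[R_\omega N_K(\rho')=(R_\omega M_K\otimes\rho')_J .\]

(a) Let $Q$ be the component of $R_\omega M_K$ in the block of $\rho^\vee$. The irreducible objects of this block are the $\rho'^\vee$. Assume $Q\ne0$, and let $H_i(Q)$ be its lowest nonzero homology group. This group is finitely generated, so it has an irreducible quotient $\rho'^\vee$. Then $H_i((Q\otimes\rho')_J)\neq0$, which forces $i=d$.

For every $\rho'$, the group $\Tor_1^J(H_d(Q),\rho')$ is a quotient of $H_{d+1}((Q\otimes\rho')_J)=0$. So $\Ext^1_J(H_d(Q),-)$ vanishes on all irreducible objects of the block. The block is the category of modules over an algebra that is finite over its noetherian center. Hence $H_d(Q)$ is projective.

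Therefore $Q\simeq H_d(Q)[d]\oplus Q'$, where $Q'$ has homology only in degrees $>d$. The argument of the first paragraph, applied to $Q'$, shows that $Q'=0$. Now (a) follows from \eqref{homology}.

(b) By (a), $\chi_\omega(K,\rho)=(-1)^d\,[H^d_\omega[\rho]^K]$. By \eqref{AK} and Lemma \ref{basic}(1), $H^d_\omega[\rho]$ has finite length as a representation of $G$. So (b) follows from Theorem \ref{main}(2), applied with $K$ small enough.

(c) Let $\phi$ be the parameter of $\rho$, and let $\gamma\in W_E$ be a Frobenius element. By \cite[Th.~1.3]{Ko}, the irreducible $W_E$-constituents of $H^d_\ell[\rho]$ occur, up to a fixed twist and duality, in $r_\mu\circ\phi$. Some power of $\phi(\gamma)$ lies in $S_\phi$, so a further power is central in $\wh G$ and acts on $r_\mu$ by a scalar. Hence all eigenvalues of $\gamma$ on $H^d_\ell[\rho]^K$ have the same absolute value.

By (b) the same holds on $H^d_p[\rho]^K$. The relation $N\varphi=p\varphi N$ shows that the monodromy operator $N$ multiplies generalized eigenvalues of $\gamma$ by a nontrivial power of $p$. So it is zero.
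\end{proof}

\end{document}
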